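\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}
\theoremstyle{definition}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1.}}{\hfill\qed\par\medskip}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\nn{\mathbf{n}}
\def\tg{\mathbf{t}}
\def\Loop{\operatorname{Loop}}
\def\Rot{\operatorname{Rot}}

\title{Polygonal Outer Billiards with Large Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the outer billiard about any convex polygon has at least quadratic complexity, as conjectured by Gutkin and Tabachnikov. For every $d$ we construct a convex polygon with $O(d)$ sides for which the complexity and the number of periodic families grow faster than $n^d$. The same growth occurs for polygon exchanges and for billiards in non-convex rational polyhedra.
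\end{abstract}
\maketitle

\section{Introduction}
Let $P$ be a convex polygon with $k$ vertices. For a vertex $v$, let $D_v$ be the set of points $z$ such that all other vertices lie strictly to the left of the directed line from $z$ to $v$. These sets are disjoint open cones, and they fill the exterior of $P$ up to $k$ rays. The \emph{outer billiard map} $T$ acts on $D_v$ as the point reflection $Tz=2v-z$. It is injective, and outside a countable union of lines all its forward and backward iterates are defined. An orbit is coded by the vertices in which it is reflected, and the \emph{complexity} $p(n)$ is the number of words of length $n$ which occur in these codes.

Piecewise isometries have zero entropy (\cite{GH}, \cite{Bu}), and for outer billiards E.~Gutkin and S.~Tabachnikov \cite{GT} obtained the polynomial bounds
$$cn\le p(n)\le Cn^{r+2},$$
where $r\le k-1$ is the rank of the group generated by the side vectors of $P$. They showed that the growth is quadratic for lattice polygons and conjectured a quadratic lower bound for all polygons (footnote 17 of the arXiv version). N.~Bedaride and J.~Cassaigne \cite{BC} treated the regular polygons with $3$, $4$, $5$, $6$ and $10$ sides, where the growth is again quadratic. Periodic orbits always exist, by a theorem of C.~Culter (see \cite{T}). To our knowledge no polygon with superquadratic complexity was known, and it was open whether the exponent in the upper bound has to depend on the polygon at all.

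In this article we prove the conjectured lower bound and reduce the upper bound by one power of $n$ (Theorem \ref{general}); both arguments are short. Our main result is that the exponent can be arbitrarily large, even if only periodic orbits are counted (Theorem \ref{main}). In fact the largest exponent among $k$-gons is of order $k$ (Corollary \ref{order}). The construction also gives polygon exchanges (Theorem \ref{exchange}) and rational polyhedra (Theorem \ref{polyhedron}) with arbitrarily large exponents.

The proof goes through piecewise translations which we call circuits (Theorem \ref{circuit}). We use first return maps of rotations to imitate $d+1$ steps of a baker's map at infinitely many scales, and then build a convex polygon whose outer billiard follows the circuit. Several of the ingredients are borrowed. Circuits are a special kind of reversible flowchart \cite{YAG}, we close orbits by running a computation backwards as in \cite{Ben}, the parameters are chosen by successive approximation in the spirit of \cite{AK}, and our use of mirrors in space resembles that of \cite{RTY}. R.~Schwartz \cite{S} has related outer billiards to polytope exchanges in the opposite direction, starting from the polygon.

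\section{The results}

We begin with the bounds which hold for every table.

\begin{theorem}\label{general}
If $P$ is a convex $k$-gon whose side vectors generate a group of rank $r$, then there is a constant $C$ such that for all $n\ge1$
$$\frac{k}{32}\,n^2-Cn\le p(n)\le Cn^{r+1}.$$
\end{theorem}

Two periodic orbits belong to the same \emph{family} if their codes agree up to a shift. Let $N(n)$ be the number of families containing an orbit of period at most $n$. Two sequences with periods at most $n$ which agree in $2n$ consecutive places are equal \cite{FW}, thus
\begin{equation}\label{pN}
p(2n)\ge N(n).
\end{equation}
We say that a function \emph{grows faster than $n^d$} if its quotient by $n^d$ tends to infinity. Note that this concerns all large $n$, not only a subsequence. Throughout, $d$ is a positive integer.

\begin{theorem}\label{main}
For every $d$ and every $k\ge 8000(d+1)$ there is a convex $k$-gon for which $N(n)$ and $p(n)$ grow faster than $n^d$.
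\end{theorem}

Let $E(k)$ be the supremum of $\liminf_{n\to\infty}\log p(n)/\log n$ over all convex $k$-gons. Theorems \ref{general} and \ref{main} determine its order.

\begin{corollary}\label{order}
For all $k\ge 3$ we have $\max\{2,\lfloor k/8000\rfloor-1\}\le E(k)\le k$. The same holds with $\limsup$ in place of $\liminf$.
\end{corollary}

We have not tried to optimize the constant. The polygons we construct are very special, and the method gives no information on typical ones.

\medskip
\noindent{\bf Question:} What is the smallest $k$ with $E(k)>2$? Is $p(n)=n^{2+o(1)}$ for almost every polygon?
\medskip

A \emph{polygon exchange} cuts a rectangle into finitely many convex polygons and translates these pieces so that they tile the rectangle again. We code the orbits which avoid the boundaries by the pieces they visit, and define $p(n)$ and $N(n)$ as before. For an interval exchange the complexity is at most linear, whatever the number of intervals. In the plane there is no such universal exponent.

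\begin{theorem}\label{exchange}
For every $d$ there is a polygon exchange with $O(d)$ pieces, all of whose sides have slope $0$, $\pm1$ or $\infty$, for which $N(n)$ and $p(n)$ grow faster than $n^d$.
\end{theorem}

Finally we consider ordinary billiards. In a rational polygon the complexity in a fixed direction is at most linear \cite{H}, and the number of periodic families is at most quadratic \cite{M}. A polyhedron is \emph{rational} if the linear parts of the reflections in its faces generate a finite group. Quadratic directional complexity has been found for the cube \cite{AMST} and for some right prisms \cite{Bed}. This does not extend to all rational polyhedra. We code orbits by the faces they hit.

\begin{theorem}\label{polyhedron}
For every $d$ there is a rational polyhedron in $\R^3$ with $O(d)$ faces such that, counting only the orbits which start in one fixed direction, $N(n)$ and $p(n)$ grow faster than $n^d$.
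\end{theorem}

This polyhedron is a rectangular box from which disjoint convex obstacles have been removed. We make no claim about convex polyhedra.

\section{Circuits}

A \emph{circuit} is a finite directed graph with the following structure. Its edges are called \emph{wires} and its vertices \emph{nodes}. Each node is either a \emph{split}, with one incoming and two outgoing wires, or a \emph{merge}, with two incoming wires and one outgoing wire. At each node the two wire ends of the same kind are labelled $+1$ and $-1$. Each node $\nu$ carries a non-constant affine function $\lambda_\nu:\R^2\to\R$, and each wire $w$ carries a vector $\tau(w)\in\R^2$.

A \emph{transition} at $\nu$ is a pair $(w,w')$ such that $w$ ends at $\nu$ and $w'$ starts at $\nu$. Exactly one of the two ends involved has a label, which we denote by $\sigma(w,w')$. A \emph{trajectory} is a sequence $(w_t,z_t)$ of wires and points of $\R^2$ such that, for each $t$, the pair $(w_t,w_{t+1})$ is a transition at some node $\nu$ and
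$$z_{t+1}=z_t+\tau(w_t),\qquad \sigma(w_t,w_{t+1})\,\lambda_\nu(z_{t+1})>0.$$
Thus at a split the position of the point decides where it goes, while at a merge the position has to tell where it came from. The sequence $(w_t)$ is the \emph{itinerary}. Let $N_R(n)$ be the number of itineraries, up to a shift, of periodic trajectories of period at most $n$ with $|z_t|<R$ for all $t$.

This section is devoted to the following result.

\begin{theorem}\label{circuit}
For every $d$ there are a circuit with $156(d+1)$ wires and a number $R$ such that all the lines $\lambda_\nu=0$ have slope $0$, $\pm1$ or $\infty$, and $N_R(n)$ grows faster than $n^d$.
\end{theorem}

We will use lines of slopes $0,1,2,\infty$; the shear $(x,y)\mapsto(x,y-x)$ then produces the slopes in the statement.

The circuit is assembled from \emph{blocks}. A block is like a circuit, except that one wire (the entrance) has no initial node and one wire (the exit) has no terminal node. These two wires carry the zero vector, and blocks are connected by fusing them with other wires. A \emph{run} is a trajectory from the entrance to the exit.

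Given blocks $B,B'$ and affine functions $\lambda,\lambda'$, we define the block
$$\Loop(\lambda,B,\lambda',B')$$
as follows. The entrance is the $+1$ input of a merge with function $\lambda$. This merge leads through $B$ to a split with function $\lambda'$. The $+1$ output of the split is the exit, and its $-1$ output leads through $B'$ back to the $-1$ input of the merge.

Let $u_\kappa:=(1,-\kappa)$ for $\kappa\in\{1,2\}$, and let $0<\beta<1$. The block $S$ consists of a split with function $1-\beta-x$ and a merge with function $x-\beta$, joined by two wires. One is labelled $+1$ at both ends and carries $\beta u_\kappa$, the other is labelled $-1$ at both ends and carries $(\beta-1)u_\kappa$. Every point $(x,y)$ with $0<x<1$ and $x+\beta\ne1$ runs through $S$. Its abscissa is replaced by the fractional part of $x+\beta$, and $x+y/\kappa$ is preserved. The \emph{rotation block} is
$$\Rot(\kappa,\beta):=\Loop(y,S,y,I),$$
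where $I$ is a single wire with zero vector. It has four nodes. We put
$$\Delta_q:=\{(x,y): x>0,\ y>0,\ x+y<1/q\}.$$

\begin{lemma}\label{rotation}
Suppose that $q\beta=p+\eps$ with coprime integers $p$ and $q\ge1$, and that $z$ and $z+\eps u_\kappa$ lie in $\Delta_q$. Then $\Rot(\kappa,\beta)$ has a run from $z$ to $z+\eps u_\kappa$. It makes $4q$ transitions and stays in the disc of radius $3$ about the origin.
\end{lemma}

\begin{proof}
Write $z=(x,y)$ and $c:=x+y/\kappa<1/q$. The point stays on the line $z+\R u_\kappa$, on which the ordinate is positive exactly when the abscissa is less than $c$. Both $x$ and $x+\eps$ lie in $(0,c)$, hence so does $x+l\eps/q$ for $0\le l\le q$.

After $l$ passages through $S$ the abscissa is the fractional part of $x+l\eps/q+lp/q$. For $0<l<q$ the fractional part of $lp/q$ lies in $[1/q,1-1/q]$, so the abscissa lies in $(c,1)$. The ordinate is then negative, and the point is sent back and accepted by the merge. For $l=q$ the abscissa is $x+\eps$ and the point exits. At all times the abscissa is in $(0,1)$ and the ordinate is in $(-2,2)$.
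\end{proof}

A single rotation block can perform unrelated translations at different scales, because of the next lemma.

\begin{lemma}\label{tuning}
Let $8\le q_1<q_2<\cdots$ be powers of $2$ and let $\eps_1,\eps_2,\dots$ be real numbers. There are $\beta\in(0,1)$ and odd integers $p_j$ such that $|q_j\beta-p_j-\eps_j|\le 2q_j/q_{j+1}$ for all $j$.
\end{lemma}

\begin{proof}
The numbers $(p+\eps_j)/q_j$ with $p$ odd are spaced $2/q_j$ apart. Starting from $\beta_0:=1/2$, choose one of them, $\beta_j=(p_j+\eps_j)/q_j$, with $|\beta_j-\beta_{j-1}|\le1/q_j$. The limit $\beta$ satisfies $|\beta-\beta_j|\le2/q_{j+1}$ for all $j\ge0$.
\end{proof}

\begin{proofof}{Theorem \ref{circuit}}
Put $D:=d+1$. We use coordinates $\xi,\eta$ in the plane, writing
$$[\xi,\eta]:=\xi\cdot(3,3)+\eta\cdot(2,4).$$
The lines $\eta=0$ and $\xi=0$ have slopes $1$ and $2$, and $[1,-1]=u_1$.

A \emph{translator} is a block $\Rot(1,\beta)$ followed by a block $\Rot(2,\beta')$. For $1\le i\le D$ take three translators $F_i,G_i,H_i$, with parameters to be chosen. The $i$th \emph{level} is the block $\Loop(-\eta,F_i,-\xi,G_i)$ followed by $H_i$; it has $26$ nodes. Let $B$ be the concatenation of the levels $1,\dots,D$.

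\smallskip
\emph{The scales.} Let $M:=(D+2)^2$ and $Q_m:=2^{M^m}$ for $m\ge1$. With \emph{stage $m$} we associate the numbers
\begin{gather*}
q:=Q_m,\qquad K:=Q_{m+1}^{D+1},\qquad h:=\frac1{12q},\qquad \mu:=q^{-2}K^{-D},\\
a_i:=\mu K^{D-i}\quad(0\le i\le D),\qquad b_i:=\mu K^{i-1}\quad(1\le i\le D+1).
\end{gather*}
All the $a_i$ and $b_i$ are at most $q^{-2}$. At this stage we want the translators to act as translations by the vectors
\begin{equation}\label{targets}
F_i:\ [-h-a_i,\,h+b_i],\qquad G_i:\ [h,-h],\qquad H_i:\ [h+a_i,\,-h-b_{i+1}].
\end{equation}
Each of these vectors has the form $\eps u_1+\eps'u_2$ with $\eps=\pm h+O(q^{-2})$ and $\eps'=O(q^{-2})$. We call $\eps$ and $\eps'$ the \emph{targets} at stage $m$ of the two rotation blocks of the translator.

We make two copies of $B$, one for the odd stages and one for the even stages. In each copy we choose the parameter of every rotation block by Lemma \ref{tuning}, applied to the $Q_m$ and the targets of that parity. Thus at stage $m$ each rotation block of the corresponding copy satisfies
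\begin{equation}\label{error}
q\beta=p+\tilde\eps,\qquad \gcd(p,q)=1,\qquad |\tilde\eps-\text{target}|\le 2q/Q_{m+2}.
\end{equation}

\smallskip
\emph{The ideal runs.} Fix a stage $m$ and integers $k_1,\dots,k_D\in\{1,\dots,K\}$. For $1\le i\le D+1$ let
$$\xi_i:=\frac\mu2+\sum_{l=i}^{D}(k_l-1)a_l,\qquad
\eta_i:=\frac\mu2-b_i+\sum_{l=1}^{i-1}(k_l-1)b_l.$$
Summing the geometric series gives
\begin{equation}\label{margins}
\frac\mu2\le\xi_i\le a_{i-1}-\frac\mu2,\qquad \frac\mu2-b_i\le\eta_i\le-\frac\mu2.
\end{equation}
Suppose for now that each rotation block translates by exactly its target times $u_\kappa$, and let the point $[h+\xi_i,\eta_i]$ enter level $i$. It passes the merge since $\eta_i\le-\mu/2$. After $l$ passages through $F_i$ it is at
$$[\xi_i-la_i,\ h+\eta_i+lb_i].$$
If $1\le l<k_i$ then $\xi_i-la_i\ge\xi_{i+1}\ge\mu/2$, so the point is sent through $G_i$. It reaches the merge with $\eta$-coordinate $\eta_i+lb_i\ge\mu/2$ and is accepted. If $l=k_i$ then $\xi_i-la_i=\xi_{i+1}-a_i\le-\mu/2$. The point leaves the loop, and $H_i$ takes it to
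$$[h+\xi_i-(k_i-1)a_i,\ \eta_i+k_ib_i-b_{i+1}]=[h+\xi_{i+1},\eta_{i+1}].$$
Hence the point $[h+\xi_1,\eta_1]$ runs through $B$ and passes exactly $k_i$ times through $F_i$ for every $i$. Geometrically, level $i$ cuts an $a_{i-1}\times b_i$ rectangle into $K$ columns and stacks them into an $a_i\times b_{i+1}$ rectangle. The possible runs form a $K$-ary tree of depth $D$: the numbers of choices at the levels multiply, while the times only add.

\smallskip
\emph{The true runs.} The ideal run passes through $\sum_i2k_i$ translators, thus through at most $4DK$ rotation blocks. Before and after each of them the point is within $O(q^{-2})$ of one of the points
$$[h,0]=\Big(\frac1{4q},\frac1{4q}\Big),\qquad [0,h]=\Big(\frac1{6q},\frac1{3q}\Big),$$
which lie in $\Delta_q$ at distance at least $1/(6q)$ from its boundary. Now replace every target by the number $\tilde\eps$ from \eqref{error}. This moves all these positions by $O(DKq/Q_{m+2})$, which is $o(\mu)$ as $m\to\infty$ because
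$$\frac{Kq}{\mu\,Q_{m+2}}=\frac{K^{D+1}q^3}{Q_{m+1}^M}\le Q_{m+1}^{(D+1)^2+3-M}=Q_{m+1}^{-2D}.$$
So for large $m$, uniformly in the $k_i$, the new positions lie in $\Delta_q$, and by Lemma \ref{rotation} each rotation block really carries one of them to the next. The values of $\xi$ and $\eta$ tested in the ideal run have modulus at least $\mu/2$, so their signs do not change. We obtain a true run of $B$ which stays in the disc of radius $3$, passes $k_i$ times through $F_i$, and makes $\sum_i2k_i(8q+1)\le18q\sum_ik_i$ transitions.

\smallskip
\emph{Counting.} Let $B^{-1}$ be a new block obtained from $B$ by reversing all wires and negating their vectors, keeping the labels and the functions. The runs of $B^{-1}$ are the reversed runs of $B$. Joining the exit of $B$ to the entrance of $B^{-1}$, and the exit of $B^{-1}$ to the entrance of $B$, turns every run of $B$ into a periodic trajectory. We do this for both copies of $B$ and take the disjoint union. The resulting circuit has $104D$ nodes, hence $156D$ wires.

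Given a large $n$, choose the stage $m$ with $Q_m^{D+1}\le n<Q_{m+1}^{D+1}$, that is $q^{D+1}\le n<K$. All choices $1\le k_i\le n/(36Dq)$ are allowed and give periodic trajectories of period at most $n$. Their itineraries are distinct up to a shift, since $k_i$ is the number of passages through $F_i$ between two successive visits to the entrance of $B$. Therefore
$$N_3(n)\ge\Big(\frac{n}{72Dq}\Big)^{D}\ge\frac{q}{(72D)^D}\,n^{d},$$
and $q\to\infty$ as $n\to\infty$.
\end{proofof}

\section{The proofs}

\begin{proofof}{Theorem \ref{general}}
We start with the lower bound. Let $U_v:=v-D_v$ be the open cone of directions of the support lines which touch $P$ only at $v$ and have $P$ on their left. Call two vertices $v,w$ \emph{opposite} if $U_v\cap(-U_w)\neq\emptyset$. Every vertex is opposite to some other vertex, so there are at least $k/2$ opposite pairs. We fix an order $(v,w)$ on each of them.

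Let $X$ be the open convex set of points whose code begins with $vw$. On $X$ the map $T^2$ is the translation by $V:=2(w-v)$, and
$$v-X=U_v\cap(w-v-U_w).$$
This set contains a translate of an open cone, and its recession cone is $\overline{U_v}\cap(-\overline{U_w})$. If $u\ne0$ belongs to the latter, then $P$ lies between the lines through $v$ and $w$ parallel to $u$, so $u$ is not parallel to $V$. It follows that the chords of $X$ parallel to $V$ have finite but arbitrarily large lengths. By convexity the length depends continuously on the chord, so it equals $m|V|$ for some chord whenever the integer $m$ is large.

For such $m$ there is a non-empty open set of points $z$ with $z+iV\in X$ for $0\le i<m$ and $z-V,\,z+mV\notin\overline X$. Choose one whose full orbit is defined. Its code contains an occurrence of $(vw)^m$ which is \emph{maximal}, that is, neither preceded nor followed by $vw$.

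Let $n$ be large and $n/4<m\le n/2-2$. There are $n-2m-3$ windows of length $n$ which contain this occurrence and at least two more letters on each side. The word in such a window determines the pair $(v,w)$, the number $m$ and the position of the occurrence. Indeed, two such occurrences in one word are both longer than $n/2$ and lie within $n-4$ places, so they overlap in at least five letters. Hence they have the same pair and start at places of the same parity, and by maximality they coincide. Thus
$$p(n)\ge\frac k2\sum_{n/4<m\le n/2-2}(n-2m-3)=\frac k{32}n^2-O(n).$$

For the upper bound we use, as in \cite{GT}, the growth of the group generated by the reflections in the vertices. Fix a vertex $v_*$. A product of at most $n$ reflections has the form $z\mapsto z+2u$ or $z\mapsto2v_*-z+2u$, where $u$ is a sum of at most $n$ differences of vertices. So there are $O(n^r)$ such products.

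The points whose code begins with a word $v_0\dots v_{n-1}$ form the open convex polygon $Y=\bigcap_{i<n}g_i^{-1}D_{v_i}$, where $g_i$ is the composition of the first $i$ reflections. Since $Y$ contains no line, it has a vertex $z$. This vertex is the intersection of two non-parallel lines $g_i^{-1}\ell$ and $g_j^{-1}\ell'$, where $i\le j<n$ and $\ell,\ell'$ contain sides of $P$. The point $g_iz$ is determined by $\ell$, $\ell'$ and $g_jg_i^{-1}$. The lines through it parallel to the sides of $P$ define at most $2k$ sectors, and $T^iY=g_iY$ contains the tip of one of them. For fixed $i$, the sets $T^iY$ belonging to different words are disjoint. Thus the word is determined by $i,\ell,\ell',g_jg_i^{-1}$ and the sector, which gives $p(n)=O(n^{r+1})$.
\end{proofof}

\begin{proofof}{Theorem \ref{main}}
Consider the circuit of Theorem \ref{circuit}, with $W=156(d+1)$ wires, and note that $k\ge47W+16$. We will construct a convex $k$-gon with
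\begin{equation}\label{goal}
N(48n)\ge N_R(n)\quad\text{for all }n.
\end{equation}
Together with \eqref{pN} this proves the theorem. Each wire will be represented by a polygonal path close to the boundary of a regular $48$-gon, and the midpoints of its segments will be vertices of the table.

Put $\omega:=2\pi/48$, $\gamma:=1/(4\cos^2(\omega/2))$, and
$$\nn(\theta):=(\cos\theta,\sin\theta),\qquad \tg(\theta):=(-\sin\theta,\cos\theta).$$
Indices $j$ are taken modulo $48$, and an index is \emph{special} if it is divisible by $6$. Each $\lambda_\nu$ is a positive multiple of $\langle z-o_\nu,\nn(j_\nu\omega)\rangle$ for some point $o_\nu$ and some special index $j_\nu$. We measure positions at the node $\nu$ from $o_\nu$; this adds $o_\nu-o_{\nu'}$ to the vector of a wire from $\nu$ to $\nu'$. After increasing $R$ we may thus assume that
$$\lambda_\nu(z)=\langle z,\nn(j_\nu\omega)\rangle.$$

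\smallskip
\emph{Step 1: offsets.} The \emph{visits} of a wire $w$ from $\nu$ to $\nu'$ are the pairs $(w,j)$, where $j$ runs cyclically through $j_\nu+1,\dots,j_{\nu'}-1$; there are $47$ of them if $j_\nu=j_{\nu'}$. The number of visits of a wire is odd and lies between $5$ and $47$. We will assign a real number $y(w,j)$ to each visit. We set $y(w,j_\nu)=y(w,j_{\nu'})=0$ and, for each visit,
$$s(w,j):=\gamma\big(y(w,j-1)+2\cos\omega\cdot y(w,j)+y(w,j+1)\big).$$
We require the following.
\begin{enumerate}
\item[(a)] Different visits with the same index have different values of $y$, and the one with the larger $y$ has the strictly larger $s$.
\item[(b)] Visits with a special index have $y>0$ and $s>\gamma$.
\item[(c)] For each transition $(w,w')$ at $\nu$ we have $y(w,j_\nu-1)+y(w',j_\nu+1)=\sigma(w,w')$.
\end{enumerate}

Give distinct positive integers $c$ as numbers to all nodes and to all visits with a special index. If the visit $(w,j)$ has number $c$, let the values of $y(w,\cdot)$ at $j-1,j,j+1$ be $4c,c,-4c$. At a split with number $c$, give the last visit of the incoming wire the value $4c$, and the first visit of the outgoing wire labelled $\sigma$ the value $-4c+\sigma$. At a merge with number $c$, give the last visit of the incoming wire labelled $\sigma$ the value $4c+\sigma$, and the first visit of the outgoing wire the value $-4c$. Then (c) holds. At special indices $s=2\gamma\cos\omega\cdot y$, so (b) holds, and so does (a) for these indices. Moreover, at each index next to a special one the values of $y$ are distinct.

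It remains to fill in the other values. Let $j$ be special, let $w$ visit $j+1,\dots,j+5$, and write $\alpha:=y(w,j+1)$, $\alpha':=y(w,j+5)$. With a large constant $L$, put
$$y(w,j+2):=L^2\alpha,\qquad y(w,j+3):=\alpha,\qquad y(w,j+4):=L\alpha'.$$
The values of $s/\gamma$ at $j+1,\dots,j+5$ are then
\begin{gather*}
L^2\alpha+O(1),\qquad 2\cos\omega\cdot L^2\alpha+O(1),\qquad L^2\alpha+O(L),\\
2\cos\omega\cdot L\alpha'+O(1),\qquad L\alpha'+O(1).
\end{gather*}
For large $L$, both $y$ and $s$ order the wires in the same way as $\alpha$ at the first three indices, and in the same way as $\alpha'$ at the last two. This gives (a), and we fix such an $L$.

For each $j$ let $Z_j$ be the set of pairs $(y,s)$ of the visits with index $j$, together with $(0,\gamma)$ and $(0,-\gamma)$ if $j$ is special. By (a) and (b), $y<y'$ implies $s<s'$ for pairs in $Z_j$. Hence there is a function $\varphi_j$ such that
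\begin{equation}\label{convex}
\varphi_j(y')-\varphi_j(y)>s(y'-y)\quad\text{for all }(y,s),(y',s')\in Z_j\text{ with }y\ne y'.
\end{equation}
Indeed, take $\varphi_j$ piecewise linear, with a slope between consecutive values $y<y'$ which is larger than every $s$ paired with $y$ and smaller than every $s'$ paired with $y'$.

\smallskip
\emph{Step 2: lines.} Let $\eps>0$ be small. For each value $y$ occurring in $Z_j$ consider the line $\ell(j,y):=\{z:\langle z,\nn(\theta)\rangle=\rho\}$, directed by $\tg(\theta)$, where
\begin{equation}\label{lines}
\theta=j\omega+\eps y+O(\eps^2),\qquad \rho=1+\eps^2\big(\varphi_j(y)-y^2/2\big).
\end{equation}
The terms $O(\eps^2)$ are zero, except for some which are chosen below. The \emph{coordinate} of the point $\rho\,\nn(\theta)+t\,\tg(\theta)$ on this line is $t$. The line with data $\theta',\rho'$ meets it at the coordinate
\begin{equation}\label{meet}
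\frac{\rho'-\rho\cos(\theta'-\theta)}{\sin(\theta'-\theta)}=\tan\frac{\theta'-\theta}2+O(\eps^2),
\end{equation}
provided $\theta'-\theta$ is near $\pm\omega$. In particular $\ell(j\pm1,y')$ meets $\ell(j,y)$ at the coordinate
\begin{equation}\label{ends}
\pm\tan(\omega/2)+2\gamma\eps(y'-y)+O(\eps^2).
\end{equation}

A wire $w$ from $\nu$ to $\nu'$ determines a chain of lines: first $\ell(j_\nu,0)$, then the lines $\ell(j,y(w,j))$ of its visits, and last $\ell(j_{\nu'},0)$. The intersections of consecutive lines are the corners of a polygonal path from a point $A_w\in\ell(j_\nu,0)$ to a point $B_w\in\ell(j_{\nu'},0)$, with one segment for each visit. Let $v(w,j)$ be the midpoint of the segment of the visit $(w,j)$. Since $2\gamma\cos\omega=1-2\gamma$, formula \eqref{ends} shows that its coordinate is
\begin{equation}\label{mid}
t=\eps(s-y)+O(\eps^2),\qquad\text{where } y=y(w,j),\ s=s(w,j).
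\end{equation}
For special $j$ and $\sigma=\pm1$ let $v_j^\sigma$ be the point of $\ell(j,0)$ with coordinate $\sigma\gamma\eps$. It satisfies \eqref{mid} with $(y,s)=(0,\sigma\gamma)$. We call all the points $v(w,j)$ and $v_j^\sigma$ \emph{marked}.

Let $(w,w')$ be a transition at $\nu$ and $\sigma:=\sigma(w,w')$. By \eqref{ends} and (c), the midpoint of $B_w$ and $A_{w'}$ has coordinate $\sigma\gamma\eps+O(\eps^2)$ on $\ell(j_\nu,0)$. The derivative of the left side of \eqref{meet} with respect to $\theta'$ is close to $2\gamma\neq0$. So by changing by $O(\eps^2)$ the angle of one line, namely the line of the visit next to the labelled end of the transition, we obtain exactly
\begin{equation}\label{exact}
B_w+A_{w'}=2v^\sigma_{j_\nu}.
\end{equation}
Each labelled end belongs to only one transition, and the first and last visits of a wire are different. Hence these corrections do not interfere with each other, and \eqref{exact} holds for all transitions at once. The estimates above allow for the corrections.

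\smallskip
\emph{Step 3: the table.} Let $v$ be a marked point of $\ell(j,y)$, with pair $(y,s)$, and let $\theta',\rho'$ be the data of any other of our lines. We claim that $\langle v,\nn(\theta')\rangle<\rho'$ if $\eps$ is small. If the other line has index $j'\neq j$, the two sides tend to $\cos((j'-j)\omega)$ and $1$. If it is $\ell(j,y')$ with $y'\ne y$, then \eqref{lines} and \eqref{mid} give
\begin{align*}
\rho'-\langle v,\nn(\theta')\rangle&=\rho'-\rho\cos(\theta'-\theta)-t\sin(\theta'-\theta)\\
&=\rho'-\rho+\eps^2\big((y'-y)^2/2-(s-y)(y'-y)\big)+O(\eps^3)\\
&=\eps^2\big(\varphi_j(y')-\varphi_j(y)-s(y'-y)\big)+O(\eps^3),
\end{align*}
which is positive by \eqref{convex}. We now fix $\eps$.

By the claim, the convex hull of the marked points lies to the left of all our lines. The line of a visit $(w,j)$ meets the hull only in $v(w,j)$, and for special $j$ the line $\ell(j,0)$ meets it in the side $[v_j^{-1},v_j^{+1}]$. So the marked points are distinct, and they are the vertices of the hull; there are at most $47W+16\le k$ of them. Choose a side other than these eight and replace it by a nearby convex chain, whose new vertices lie strictly to the left of all our lines. In this way we get a convex polygon $P_0$ with exactly $k$ vertices which touches the lines in the same sets.

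Finally let $\delta>0$ be small. For each wire $w$ move the vertex of its last visit by $\delta\tau(w)/2$, and leave all other vertices fixed. The result is a convex $k$-gon $P$, with outer billiard map $T$.

\smallskip
\emph{Step 4: the dynamics.} Let $(w_t,z_t)$ be a trajectory with $|z_t|<R$ for all $t$, and write $w=w_t$, $w'=w_{t+1}$. Every segment of the path of $w$ has $P_0$ on its left and touches it only at its midpoint. Hence for small $\delta$, independently of the trajectory, the $T$-orbit of $A_w-\delta z_t$ is reflected successively in the vertices of the visits of $w$. Their number is odd and the last one has been moved, so the orbit arrives at
$$B_w+\delta z_t+\delta\tau(w)=B_w+\delta z_{t+1}.$$

Let $\nu$ be the node of the transition $(w,w')$ and $j:=j_\nu$. The points $B_w$, $v_j^{-1}$, $v_j^{+1}$ lie in this order on the directed line $\ell(j,0)$, and all other vertices lie strictly to its left. So a point near $B_w$ is reflected in $v_j^{+1}$ if it is to the right of this line, and in $v_j^{-1}$ if it is to the left. The right side is the one to which $\nn(j\omega)$ points. Since $\langle z_{t+1},\nn(j\omega)\rangle$ has the sign $\sigma=\sigma(w,w')$, we get from \eqref{exact}
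$$T(B_w+\delta z_{t+1})=2v_j^\sigma-B_w-\delta z_{t+1}=A_{w'}-\delta z_{t+1}.$$

Thus the points $A_{w_t}-\delta z_t$ lie on one orbit of $T$, at most $48$ steps apart. A periodic trajectory of period at most $n$ gives a periodic orbit of period at most $48n$. Different wires have different vertices, so the code of the orbit determines the itinerary. This proves \eqref{goal}.
\end{proofof}

\begin{proofof}{Theorem \ref{exchange}}
Take the circuit of Theorem \ref{circuit}, and let $X$ be the disjoint union of copies $X_w$ of the square $[-R,R]^2$, one for each wire. For a transition $(w,w')$ at $\nu$, let $F$ send $z\in X_w$ to $z+\tau(w)\in X_{w'}$ whenever this point lies in the square and $\sigma(w,w')\lambda_\nu(z+\tau(w))>0$. Two different transitions with the same first wire, or with the same second wire, occur at the same node with opposite labels. So $F$ is a well defined bijection from a set $U\subset X$ onto a set $V\subset X$. We extend it to a bijection $G$ of $X\times\{0,1\}$:
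$$G(z,0):=\begin{cases}(Fz,0)&\text{if }z\in U,\\(z,1)&\text{otherwise,}\end{cases}\qquad
G(z,1):=\begin{cases}(F^{-1}z,1)&\text{if }z\in V,\\(z,0)&\text{otherwise.}\end{cases}$$
Each square is cut by a bounded number of lines of slopes $0,\pm1,\infty$ into convex pieces on which $G$ is a translation. We keep the domains of the transitions as single pieces, so that trajectories with $|z_t|<R$ stay in the interiors of the pieces. Placing the squares side by side gives a polygon exchange with $O(d)$ pieces and $N(n)\ge N_R(n)$. The statement on $p(n)$ follows as in \eqref{pN}.
\end{proofof}

\begin{proofof}{Theorem \ref{polyhedron}}
Let $G$ be the exchange of Theorem \ref{exchange}, with pieces $\Pi_1,\Pi_2,\dots$ and translation vectors $(c_i,c_i')$. We carry it out by \emph{moves}, each of which slides one piece parallel to an axis. Let $L$ be large. First, for each $i$ in turn, slide $\Pi_i$ by $(iL,0)$ and then by $(0,iL)$. Afterwards, for each $i$ in turn, slide it by $(c_i-iL,0)$ and then by $(0,c_i'-iL)$. After every move the pieces have disjoint interiors, and the new position of the moved piece is disjoint from the old one.

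Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and represent a point $(x_1,x_2)$ by a billiard ball moving in the direction $e_3$ on the vertical line through it. For the move of a polygon $\Pi$ by $(a,0)$ with $a>0$ we use the two convex obstacles
\begin{align*}
O&:=\{(x_1,x_2)\in\Pi,\ 0\le x_3-x_1-b\le1\},\\
O'&:=\{(x_1,x_2)\in\Pi+(a,0),\ -1\le x_3-x_1-b+a\le0\}.
\end{align*}
A ball rising over the interior of $\Pi$ is reflected by the lower face of $O$ into the direction $e_1$. It travels the distance $a$ and is reflected by the upper face of $O'$ into the direction $e_3$. Balls rising over the interiors of the other pieces miss both obstacles. Moves in the other three directions are treated symmetrically. We choose the heights $b$ so that the successive moves take place in disjoint horizontal slabs, each above the previous one.

Now enclose everything in the box $|x_1-c|+|x_3|\le L'$, $|x_2|\le L'$. Here $c$ exceeds the first coordinate of every point of the obstacles, and $L'$ is very large. A ball which has passed all the obstacles is reflected by the four slanted walls into the directions $e_1,-e_3,-e_1,e_3$. It meets no obstacle on the way and returns to the same vertical line below all of them.

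The box minus the obstacles has $O(d)$ faces. Each is orthogonal to a vector $e_i$ or $e_i\pm e_j$, so the linear parts of the reflections belong to the symmetry group of the cube, and the polyhedron is rational. One step of $G$ corresponds to $12$ reflections, and the obstacles which are hit determine the piece. Thus distinct periodic families of $G$ of period at most $n$ give distinct periodic families of the billiard of period at most $12n$, all starting in the direction $e_3$. The statement on $p(n)$ again follows as in \eqref{pN}.
\end{proofof}

\end{document}
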